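# Real-Analytic Approximation of Foliations of 3-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth, transversely oriented foliation of a closed oriented 3-manifold with no torus leaf is a $C^0$ limit of real-analytic foliations. In particular, an atoroidal 3-manifold carries a taut analytic foliation exactly when it carries a taut smooth one. The proof combines a Nash–Moser theorem for foliations with rich holonomy, a rigidity theorem for leaves of finite type, and a modification of Denjoy blowup.

## 1. Introduction

The first theorems on codimension one foliations already separate the smooth category from the analytic one. Reeb foliated $S^3$ smoothly, while Haefliger [Ha] showed that a closed manifold with finite fundamental group has no analytic foliation. Analytic foliations cannot be cut and pasted, and the usual examples come from fibrations, circle actions and transverse projective structures; see [CM] for Seifert fibered spaces. The taut foliations of 3-manifold topology are mostly built by cutting and pasting, and many smooth ones admit no analytic structure [Ca2, §4].

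Since the work of Eliashberg and Thurston [ET], it has been natural to study foliations up to $C^0$ approximation of their tangent planes. Kazez and Roberts [KR], refining theorems of Calegari [Ca1] and Tischler, showed that in this sense leaves can always be smoothed, and that measured foliations can be replaced by fibrations. We ask how much transverse regularity can be gained when there is no invariant measure and the holonomy is allowed to change.

**Theorem 1.1.** *Every smooth, transversely oriented foliation of a closed oriented 3-manifold with no torus leaf is a $C^0$ limit of real-analytic foliations.*

By Haefliger's theorem, the hypothesis on tori cannot be dropped. No assumption is made on the homology of the manifold.

**Corollary 1.2.** *A closed oriented 3-manifold with no incompressible torus carries a taut analytic foliation if and only if it carries a taut smooth foliation. The two kinds realize the same homotopy classes of plane fields.*

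**Corollary 1.3.** *Every smooth, orientation preserving action on the circle of the fundamental group of a closed oriented surface of genus at least two is a uniform limit of analytic actions.*

For two classes of foliations the approximation holds in the $C^\infty$ topology (Theorems 4.1 and 5.1). For another class it holds without any transverse smoothness (Theorem 7.2).

Several ingredients have precedents. The linear estimate is modelled on Hörmander's weighted inequalities [Ho], and the iteration on Moser's [Mo]. The alternative between a projective structure and non-discrete holonomy belongs to the circle of ideas of Ghys [Gh], Filimonov–Kleptsyn [FK] and Deroin [De]. Producing translations by renormalization follows Nakai [Na] and Loray–Rebelo [LR]. Filling holes with commutators goes back to Thurston [Th]. Transport along leaves from blown-up minimal sets is used for contact structures by Bowden [Bo] and Kazez–Roberts [KR2].

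Definitions and elementary lemmas are in §2. The integrability equation is linearized and solved in §3, and the nonlinear equation is solved in §4. Minimal foliations with a leaf of finite type are treated in §5. In §6 and §7 we perturb the remaining foliations until §4 applies. The proofs are completed in §8.

Throughout, $M$ is a closed, connected, oriented 3-manifold with a fixed analytic structure. Foliations have codimension one and are transversely oriented, and smooth means $C^\infty$.

## 2. Patching and affine transversals

As in [KR], a foliation is $C^{1,0}$, respectively $C^{\infty,0}$, if its leaves are $C^1$, respectively smooth, and their derivatives vary continuously. Foliations are *$C^0$ close* if their tangent plane fields are. Given a smooth transverse flow, a *flow product* is a submanifold $S\times I$ whose vertical fibers are flow segments. It is a *flow box* if $S$ is a disk and its top and bottom lie in leaves.

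We use four results from [KR].

* **(KR1)** A $C^{1,0}$ foliation is isotopic to a $C^0$ close $C^{\infty,0}$ foliation (Theorem 4.1).
* **(KR2)** A $C^{\infty,0}$ foliation can be made smooth near a compact subsurface of a leaf with trivial holonomy, by a $C^0$ small isotopy along the flow (Corollary 3.12).
* **(KR3)** A $C^{1,0}$ foliation with a nonatomic invariant measure of full support is a $C^0$ limit of smooth fibrations (Corollary 5.5).
* **(KR4)** Finitely many leaves $L$ may be blown up to products $L\times[0,1]$, carrying any prescribed $C^{1,0}$ foliation transverse to the fibers and tangent to the boundary. The result is $C^{\infty,0}$ and arbitrarily $C^0$ close to the original (Theorem 7.3, extending Dippolito [Di]).

**Lemma 2.1** (Patching). *Let $S\times I$ be a flow product for $\mathcal F$, and fix a partition of unity $\rho_a$ subordinate to a finite cover $\{S_a\}$ of $S$. Suppose a foliation by graphs $f^a$ is given over each $S_a$. Suppose these graphs are matched over the overlaps by increasing bijections satisfying the cocycle condition.*

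*Then the averages $\sum\rho_af^a$ of matched graphs form a foliation with these transition maps, which is smooth if the data are. It is arbitrarily $C^0$ close to $\mathcal F$ if the given foliations are sufficiently $C^0$ close to $\mathcal F$ and matched graphs are sufficiently close to each other.*

*Proof.* The averages increase strictly with the parameter, and
$$d\sum\rho_af^a=\sum\rho_a\,df^a+\sum(f^a-f^b)\,d\rho_a$$
for any index $b$ available at the point. ∎

Here is a special case. Let $\ell$ be an arc or line in a leaf, with collar $N(\ell)$. Let $N(\ell)\times K$ be an embedded flow product foliated by graphs $f_t$, $t\in K$, and let $s$ be an increasing homeomorphism of $K$. The *shear along $\ell$ by $s$* replaces $f_t$ by $(1-\rho)f_t+\rho f_{s(t)}$, where $\rho$ goes from $0$ to $1$ across the collar.

**Lemma 2.2** (Transversely analytic foliations). *A foliation defined by $C^m$ submersions $p_i:U_i\to\mathbb R$, $m\ge2$, with analytic transition maps $g_{ij}$ is a $C^{m-1}$ limit of analytic foliations.*

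*Proof.* Glue neighborhoods of the graphs of the $p_i$ by the maps $(x,t)\mapsto(x,g_{ij}(t))$. After shrinking, this gives Haefliger's analytic 4-manifold, foliated by the sets $t=\text{const}$. The graphs define a $C^m$ map from $M$ that is transverse to this foliation and pulls it back to the given one. By Grauert's theorem [Gr], this map is a $C^m$ limit of analytic maps. ∎

**Definition 2.3.** Let $\mathcal F$ be smooth.

1. $\mathcal F$ is *expanding* if, for each $x\in M$, the derivatives of holonomy along leafwise paths starting at $x$ are unbounded.
2. An *invariant quadratic differential* is a holonomy invariant distribution $u(z)\,dz^2$ on transversals.
3. An *affine transversal* is a transversal with a smooth coordinate $x\in(-R,R)$ and two properties. For some $\kappa\in(0,1)$ with $\kappa R\ge10$, the map $x\mapsto\kappa x$ is a holonomy map. On $[-R+1,R-2]$, the map $x\mapsto x+1$ is a $C^\infty$ limit of holonomy maps.

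**Lemma 2.4.** *If every leaf meets an affine transversal, then $\mathcal F$ is taut and expanding, and has no nonzero invariant quadratic differential.*

*Proof.* Each leaf meets one of the transversals twice, so it meets a closed transversal.

Each point can be moved by holonomy into $|x|\le1$. We may then dilate by $1/\kappa$ and return to $|x|\le1$ by approximate translations, with total derivative as near $1/\kappa$ as we like. Repeating this shows that $\mathcal F$ is expanding.

On $(-R+1,R-1)$, an invariant quadratic differential agrees with a 1-periodic distribution $\bar u$. The difference $\bar u(x)-\kappa^2\bar u(\kappa x)$ is a sum of distributions of periods $1$ and $1/\kappa$. It vanishes on an interval longer than $1+1/\kappa$, hence everywhere. Thus $\bar u$ has all the periods $\kappa^n$, so it is constant, and the constant is zero. By invariance the differential vanishes on every transversal. ∎

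## 3. The linearized equation

In this section $\mathcal F$ is smooth, taut and expanding, and has no nonzero invariant quadratic differential.

Choose finitely many smooth vector fields $X_j$ spanning $T\mathcal F$. If a defining form is written $\omega=e^\varphi dz$ in foliated charts, the functions $\eta_j=X_j\varphi$ are globally defined.

**Lemma 3.1** (An adapted defining form). *There is an $\omega$ such that $\sum X_j\eta_j>0$ wherever all the $\eta_j$ vanish.*

*Proof.* The operator $\Delta=\sum X_j^2$ acts on the $n$-th power of the conormal bundle by $\Delta(\psi\,dz^n)=(\Delta\psi)\,dz^n$. Fix a defining form $\omega_0$.

Given $x$, choose a leafwise path to a point $y$ whose holonomy expands by more than 2. Lifting it to the universal cover of the leaf gives a foliated immersion of $D\times(-1,1)$, where $D$ is the unit disk, with $y=(0,0)$ and $x=(p,0)$, $p\neq0$. Scale $z$ and shrink its range so that $dz>\omega_0$ at $x$, and $dz<\omega_0/2$ over a disk $|q|\le\rho<|p|$.

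Let $\psi=\chi(z)\exp(-a/(1-|q|^2))$, where $\chi\ge0$ is a bump function with $\chi(0)>0$. For large $a$, we have $\Delta\psi\ge0$ where $|q|\ge\rho$, and $\Delta\psi>0$ at $x$. The push-forward $s_x\ge0$ of $\psi\,dz^n$ therefore satisfies $\Delta s_x\ge-C2^{-n}\omega_0^n$ everywhere and $\Delta s_x\ge(c-C2^{-n})\omega_0^n$ near $x$. The constants and the neighborhood do not depend on $n$.

Sum over a finite cover, take $n$ large, and add a small positive multiple of $\omega_0^n$. This gives $s>0$ with $\Delta s>0$. For $\omega=s^{1/n}$, that inequality reads $\sum X_j\eta_j+n\sum\eta_j^2>0$. ∎

By tautness there is a closed 2-form $\Omega$ positive on $T\mathcal F$ [Su]. Let $Z$ span its kernel, with $\omega(Z)=1$. The flow of $Z$ preserves $\mathrm{vol}=\omega\wedge\Omega$. Write $U_t$ for pullback by this flow. On $L^2$ it is a unitary group, and on each $C^l$ its norm grows at most exponentially.

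A tensor $f$ is *$r$-analytic* in a Banach space $B$ if $t\mapsto U_tf$ extends continuously to $|\mathrm{Im}\,t|\le r$, holomorphically in the interior. Put
$$\|f\|_{B,r}=\sup_{|y|\le r}\|U_{iy}f\|_B .$$
Call $f$ *entire* if this holds for all $r$ in all $C^l$. Averaging $U_tf$ against narrow Gaussians shows that entire tensors are dense.

Choose entire real vector fields $V_j$ close to $X_j$, and replace $X_j$ by $V_j-\omega(V_j)Z$. The conclusion of Lemma 3.1 persists. For a tuple of functions $b=(b_j)$, put $\beta(b)=\sum b_j\,i_{V_j}\Omega$. If $\alpha(Z)=1$, define
$$\mathcal L_\alpha b=(\alpha\wedge d\beta+\beta\wedge d\alpha)/\mathrm{vol}.$$
This is the linearization of $\alpha\wedge d\alpha$. Its transpose is $-P$, where
$$P_j=V_j-\alpha(V_j)Z+(\text{a function}).$$

Write $P^0$ for $P$ when $\alpha=\omega$. Integration by parts shows that $P^0u=0$ means $du\wedge\omega+2u\,d\omega=0$. This says that $u\,\omega^2$ is an invariant quadratic differential. Thus $P^0$ is injective on distributions. Note also that $\omega([Z,X_j])=\eta_j$.

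**Proposition 3.2** (A uniform right inverse). *There are $k,m,\delta,C$ with the following property. Let $0<r\le\delta$. Let $\alpha$ be a real $r$-analytic form with $\alpha(Z)=1$ and $\|U_{iy}\alpha-\omega\|_{C^m}\le\delta$ for $|y|\le r$. Then, for real $f$, the equation $\mathcal L_\alpha b=f$ has a real solution with*
$$\|b\|_{L^2,r}\le C\sum_{l\le k+1}\|Z^lf\|_{H^{-1},r},$$
*whenever the right side is finite.*

*Proof.* We choose large parameters $k$ and $\lambda$, in that order, put $m=k+10$, and choose $\delta$ last. In Steps 1–3, constants $C$ are independent of these choices, and $C_k$ may depend on $k$. Unmarked norms are $L^2$ norms, summed over $j$ when appropriate.

*Step 1: conjugation.* Put $A=(\lambda+Z)^{-1}$ and $w=(\lambda+Z)^k\cos(rZ)$. By the spectral theorem, $\cos(rZ)\ge1$ and $\|\tan(rZ)\|\le1$.

Let $u$ be real and entire, and let $v=w^{-1}u$. The operators $A$ and $\sec(rZ)$ are averages of $U_t$ against kernels decaying like $e^{-\lambda|t|}$ and $e^{-\pi|t|/2r}$. Hence $U_tv$ is entire with values in $C^2$, which justifies the calculations below.

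Write $U_{ir}P_jU_{-ir}=R_j+irQ_j$, with $R_j$ and $Q_j$ real. Since $U_{\pm ir}=\cos(rZ)\pm i\sin(rZ)$,
$$w^{-1}P_ju=A^k\big(R_j+r\tan(rZ)Q_j\big)A^{-k}v. \tag{1}$$
As $\delta\to0$, the coefficients of $R_j$ and $Q_j$ tend in $C^{k+5}$ to those of $P_j^0$ and $[Z,P^0_j]$.

Let $Y_j$ be the vector field part of $R_j$, and put $N(v)=\|v\|+\|Yv\|$. The $Y_j$ and $Z$ span $TM$. So every first order operator can be written $Z\circ a+\sum m_jY_j+c$, with coefficients depending continuously on the data. Let $a_j$ and $\zeta_j$ be the coefficients $a$ of $[Z,Y_j]$ and $Q_j$. Both tend to $\eta_j$ as $\delta\to0$.

The identity $YA=AY+A[Z,Y]A$ gives, for large $\lambda$,
$$\|Av\|_{H^1}\le CN(v). \tag{2}$$

*Step 2: the principal part.* Define, using principal values,
$$E=\frac r\pi\int_{-r}^r(1-U_t)\frac{dt}{t^2},\qquad H=\frac1\pi\int_{-r}^rU_t\frac{dt}t,\qquad G=k+E.$$
The spectral theorem shows that $E\ge0$ and that $H$ is uniformly bounded. It also shows that each of $E$, $-rZH$ and $-rZ\tan(rZ)$ differs from $r|Z|$ by a uniformly bounded operator. Taylor expansion of $U_ta$ gives
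$$\|[E,a]\|\le Cr\|a\|_{C^2} \tag{3}$$
for any function $a$.

For a first order operator $W$ we have
$$A^kWA^{-k}=\sum_l\binom kl(-A)^l\,\mathrm{ad}_Z^lW .$$
Insert this in (1). Use $\|A\|\le1/\lambda$, $AZ=1-\lambda A$, and $\|Aav\|\le C\|Av\|$. Once $\delta$ is so small that $k|a_j-\zeta_j|\le1$, we obtain
$$w^{-1}P_ju=(Y_j-\zeta_jG)v+e_j, \tag{4}$$
where
$$\|e\|\le C\|v\|+C_k(\lambda^{-1}+\delta)N(v)+C_k\lambda\|Av\|.$$

*Step 3: positivity.* Put $W=\sum\zeta_jY_j$. We claim that
$$\|[E,W]v\|\le C\big(\|\zeta Gv\|+N(v)\big). \tag{5}$$

If $W_t$ is a $C^1$-bounded family of first order operators, then $\|\int_{-r}^rW_tU_tv\,dt\|\le CN(v)$. To see this, move $U_t$ to the left and integrate the term containing $Z$ by parts in $t$.

Apply this to the Taylor remainders of $U_tWU_{-t}$ and $U_t[Z,W]U_{-t}$. Up to errors bounded by $CN(v)$, we get
$$[E,W]v\equiv-r[Z,W]Hv\equiv-rH[Z,W]v\equiv\sum E(a_j\zeta_jv).$$
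Now (3) and $0\le E\le G$ give (5).

Since $W^*=-W-\mathrm{div}\,W$,
$$\|(Y-\zeta G)v\|^2=\|Yv\|^2+\|\zeta Gv\|^2+\langle(\mathrm{div}\,W)Gv,v\rangle-\langle[E,W]v,v\rangle.$$
By Lemma 3.1 there are fixed $c,C_1>0$ such that $\mathrm{div}\,W+C_1|\zeta|^2-c=s^2$, with $s$ bounded away from zero. By (3),
$$\langle s^2Gv,v\rangle\ge\langle Gsv,sv\rangle-C\|v\|^2\ge-C\|v\|^2 .$$
Also $\langle Gv,v\rangle\ge k\|v\|^2$. With (5) and the Cauchy–Schwarz inequality, this yields
$$\|(Y-\zeta G)v\|^2\ge\tfrac12\|Yv\|^2+(ck-C)\|v\|^2 .$$
Now fix $k$ large and then $\lambda$ large. For small $\delta$, (4) gives
$$N(v)\le C\big(\|w^{-1}Pu\|+\|Av\|\big), \tag{6}$$
where $C$ may now depend on $k$ and $\lambda$.

*Step 4: compactness.* For small $\delta$, the last term of (6) can be omitted. Otherwise there are data with $\delta_n\to0$, $N(v_n)=1$ and $\|w_n^{-1}P_nu_n\|\to0$. By (2), (6) and Rellich's theorem, a subsequence of $v_n$ converges weakly to some $v\ne0$.

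The term of (1) involving $Q_j$ equals $r\tan(rZ)Z\zeta_jv_n+O(r)$, so it tends to zero as a distribution. Hence $P^0(\lambda+Z)^kv=0$. Both $P^0$ and $(\lambda+Z)^k|_{L^2}$ are injective, which is a contradiction.

*Step 5: duality.* Since $\langle f,u\rangle=\langle(\lambda-Z)w^*f,Av\rangle$, estimate (2) and Step 4 give
$$|\langle f,u\rangle|\le C\|(\lambda-Z)w^*f\|_{H^{-1}}\,\|w^{-1}Pu\|.$$
By the Hahn–Banach theorem there is a real $B\in L^2$, of norm at most $C\|(\lambda-Z)w^*f\|_{H^{-1}}$, with $\langle f,u\rangle=-\langle B,w^{-1}Pu\rangle$ for all entire $u$. Then $b=(w^*)^{-1}B$ solves $\mathcal L_\alpha b=f$, and $\|b\|_{L^2,r}\le2\|B\|$. ∎

## 4. Analytic approximation of expanding foliations

**Theorem 4.1.** *A smooth, taut, expanding foliation with no nonzero invariant quadratic differential is a $C^\infty$ limit of analytic foliations.*

*Proof.* Keep the notation of §3, and enlarge $m$ arbitrarily. Put $p=m+3$ and $\vartheta=1/(2p)$, and fix $j$ with $j\vartheta/(1+\vartheta)\ge p+1$.

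*Smoothing operators.* Let $S_Ku=\sum\rho_K*(\chi_iu)$. Here $\chi_i$ is a partition of unity in charts, and $\rho_K$ is a mollifier of scale $1/K$ whose moments of orders $1,\dots,j$ vanish. For first order operators $W$,
$$\begin{aligned}
\|S_Ku\|_{C^l}&\le C_lK^{l+2}\|u\|_{L^2},\\
\|u-S_Ku\|_{C^0}&\le CK^{-j}\|u\|_{C^j},\\
\|[W,S_K]u\|_{H^{-1}}&\le CK^{-1}\|W\|_{C^2}\|u\|_{L^2}.
\end{aligned} \tag{7}$$
For the last estimate, write $W$ in divergence form. Use that $[a,\rho_K*]$ has norm $O(1/K)$ on $L^2$, that $\sum[W,\chi_i]=0$, and that $\rho_K*-1$ has norm $O(1/K)$ from $L^2$ to $H^{-1}$.

Put $\bar S_K=\int g(t)U_tS_KU_{-t}\,dt$, where $g$ is a Gaussian of integral one. Conjugating by $U_{iy}$ replaces $g(t)$ by $g(t-iy)$. Gaussian decay dominates the growth of $U_t$. So $\bar S_K$ satisfies (7) in the $r$-analytic norms, uniformly for $r\le1$.

*The first approximation.* Let $\psi$ be a polynomial times a Gaussian, with integral one and vanishing moments of orders $1,\dots,N$, where $N=8p(k+1)$. For small $\sigma>0$, put $\alpha_0=\int\psi(t)U_{\sigma t}\omega\,dt$. For $|y|\le\sigma$, a shift of contour shows that $U_{iy}\alpha_0$ is the degree $N$ Taylor polynomial of $t\mapsto U_t\omega$ at $iy$, up to $O(\sigma^{N+1})$ in each $C^l$. Since $\omega\wedge d\omega=0$,
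$$\|\alpha_0\wedge d\alpha_0\|_{C^0,\sigma}=O(\sigma^{N+1}).$$

*The iteration.* Set
$$K_0=\sigma^{-8(k+1)},\qquad K_{n+1}=K_n^{1+\vartheta},\qquad r_n=\sigma(1+2^{-n})/2 .$$
We construct real forms $\alpha_n$ with $\alpha_n(Z)=1$ such that $f_n=\alpha_n\wedge d\alpha_n/\mathrm{vol}$ satisfies $\|f_n\|_{H^{-1},r_n}\le K_n^{-p}$. This holds for $n=0$ when $\sigma$ is small.

Proposition 3.2 and Cauchy's estimates give a solution of $\mathcal L_{\alpha_n}b=-f_n$ with
$$\|b\|_{L^2,r_{n+1}}\le C(r_n-r_{n+1})^{-k-1}K_n^{-p}\le K_n^{-p+1/4}.$$
Put $\beta_n=\beta(\bar S_{K_n}b)$ and $\alpha_{n+1}=\alpha_n+\beta_n$. All norms below are taken on the strip of width $r_{n+1}$.

By (7), $\|\beta_n\|_{C^m}\le CK_n^{-3/4}$. So the hypothesis of Proposition 3.2 holds at every stage. Also $\|\alpha_n\|_{C^{j+1}}\le CK_{n-1}^j$, where $K_{-1}=1$. The tame product estimate then gives $\|f_n\|_{C^j}\le CK_{n-1}^j$. Now
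$$f_{n+1}=(1-\bar S_{K_n})f_n+[\mathcal L_{\alpha_n},\bar S_{K_n}]b+\beta_n\wedge d\beta_n/\mathrm{vol}.$$
In $H^{-1}$, the three terms are bounded respectively by
$$C(K_{n-1}/K_n)^j,\qquad CK_n^{-p-3/4},\qquad CK_n^{13/2-2p}.$$
For small $\sigma$, their sum is at most $K_n^{-p-1/2}=K_{n+1}^{-p}$. This completes the induction.

The limit $\alpha$ is integrable, $\sigma/2$-analytic in $C^m$, and $C^m$ close to $\omega$. In coordinates with $Z=\partial_z$, its coefficients extend holomorphically in $z$. Holonomy between orbits of $Z$ is found by solving ordinary differential equations with these coefficients, so it is analytic in the time parameter. Lemma 2.2 applies, and $m$ was arbitrary. ∎

## 5. Leaves of finite type

A surface has *finite type* if its fundamental group is finitely generated.

**Theorem 5.1.** *Let $\mathcal F$ be a smooth minimal foliation having a leaf $L$ of finite type with nontrivial linear holonomy. Then $\mathcal F$ is transversely projective or has an affine transversal. In either case it is a $C^\infty$ limit of analytic foliations.*

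*Proof.* The last assertion follows from Lemmas 2.2 and 2.4 and Theorem 4.1.

By Sternberg's linearization theorem, there is a transversal $T=(-1,1)$, with $0\in L$, on which a loop $\gamma$ has holonomy $x\mapsto\kappa x$, $0<\kappa<1$. We also write $\kappa$ for this map.

To get an affine transversal, it suffices to find holonomy maps
$$g_n\to\mathrm{id}\ \text{ in } C^\infty[-\tfrac12,\tfrac12],\qquad g_n(0)\ne0. \tag{8}$$
Indeed, fix a small $\epsilon$ and choose $j=j(n)\ge0$ with $\kappa\epsilon\le|\kappa^{-j}g_n(0)|\le\epsilon$. A subsequence of $\kappa^{-j}g_n\kappa^j$ converges to a small nonzero translation. Now rescale the coordinate.

*Case 1: $\pi_1(L)$ is nonabelian.* Because of the contraction, $\mathcal F$ has no invariant measure. Hence $L$ contains no sequence of compact subsurfaces with bounded boundary length and unbounded area [GP]. The ends of $L$ are annuli. It follows that essential loops of bounded length cannot leave every compact subset of $L$.

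Let $g$ be the holonomy of a nontrivial commutator in $\pi_1(L)$, so that $g'(0)=1$. If $g$ fixes a point of $L\cap T$ near $0$, the commutator lifts there to a loop of bounded length. This loop is essential, since leaves are $\pi_1$-injective [No]. Consequently $g$ moves every nonzero point of $L\cap T$ sufficiently near $0$.

Fix a holonomy map $f$ with $f(0)$ small and nonzero. The maps $f^{-1}\kappa^{-n}g\kappa^nf$ tend to the identity on a fixed neighborhood of $0$, and they move $0$. Conjugating by a fixed power of $\kappa$ gives (8).

*Case 2: $L$ is an annulus.* Suppose first that every holonomy germ from $(T,0)$ to $T$ has zero Schwarzian derivative at $0$. By the chain rule, every holonomy map of $T$ then has zero Schwarzian on the dense set $L\cap T$. So $\mathcal F$ is transversely projective.

We may therefore assume that one such germ $g$ has Schwarzian $\sigma\ne0$ at $0$.

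Enlarge $T$ to a finite disjoint union $\mathcal T$ of parametrized transversals, of finite length, meeting every leaf. In the plane $\widetilde L$, the points over $\mathcal T$ form a uniformly locally finite, $C_0$-dense set $\mathcal N$, with a base point $o$ over $0$. Call two of these points *adjacent* if their distance is at most $4C_0$.

For $p\in\mathcal N$, let $h_p$ be the holonomy germ from $o$ to $p$, and let $S(p)$ be its Schwarzian at $0$. Let $J$ be the smooth function on $\widetilde L$ giving the norm of the derivative of holonomy from $o$. For adjacent points,
$$J(p)\asymp J(p'),\qquad |S(p)-S(p')|\le CJ(p)^2. \tag{9}$$

Fix $k\ge2$. For $1\le j\le k$, let $r_j$ be the ray from $o$ that follows $\gamma$ for $j$ turns, then the path defining $g$, and then $\gamma$ forever. Along $r_j$, the function $J$ decays exponentially and $S$ tends to $\kappa^{2j}\sigma$. These $k$ limits are distinct. Choose $B\ge1$ bounding the sum of $J$ along a chain of adjacent points following any one of the rays.

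Let $\delta$ be a very small, generic value of $J$. The ray $r_j$ crosses some component $C_j$ of $\{J=\delta\}$ an odd number of times. The points of $\mathcal N$ within $C_0$ of $C_j$ form a set $\mathcal N_j$ that is connected by adjacency, and on which $J\asymp\delta$.

* If $C_j$ is a line, then $\mathcal N_j$ is infinite.
* If $C_j$ is a circle, it encloses $o$ and so meets every ray. By (9), $\mathcal N_j$ then has at least $c_k\delta^{-2}$ points, for some $c_k>0$ independent of $\delta$.

We can thus choose a connected subset of $\mathcal N_j$ with $\lceil B/\delta\rceil$ points, including one near $C_j\cap r_j$. On this subset $S$ varies by $O(B\delta)$. For small $\delta$, the $k$ subsets are therefore disjoint.

We now have at least $kB/\delta$ points $p$, each with $J(p)\asymp\delta$, and each reached from $o$ by a chain along which $\sum J\le CB$. Apply the Denjoy–Schwartz distortion estimate, differentiating the chain rule for $\log h_p'$. It shows that $h_p$ is defined on $|x|\le c/B$, and that $|(\log h_p')^{(l)}|\le C_lB^l$ there for $l\ge1$. The constants do not depend on $k$, $B$ or $\delta$.

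Choose $\nu$ with $\kappa c/B\le\kappa^\nu\le c/B$, and put $H_p=h_p\kappa^\nu$. The maps
$$(B/\delta)\big(H_p-H_p(0)\big)$$
lie in a fixed $C^\infty$-precompact family, with derivatives bounded below.

For any $\theta>0$, some interval of length $\theta\delta/B$ in $\mathcal T$ contains at least $c'k\theta$ of the values $H_p(0)$, counted with multiplicity. Let $k\to\infty$ and apply the pigeonhole principle. We find pairs $p\ne p'$ with $H_{p'}^{-1}H_p\to\mathrm{id}$ in $C^\infty[-\frac12,\frac12]$.

If such a map fixed $0$, then $p$ and $p'$ would differ by a nontrivial element of $\pi_1(L)=\mathbb Z$. Its derivative at $0$ would be bounded away from $1$, which is impossible. This proves (8). ∎

## 6. Opening a Denjoy blowup

A simple closed curve in a leaf is *attracting* if its holonomy is a two-sided topological contraction. We consider the following condition.

> $(*)$ Every minimal set contains either a leaf of genus at least two, or both an attracting curve and a leaf with infinitely many ends.

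**Definition 6.1.** A *spanning family* is a finite set of disjoint compact surfaces in leaves, each of genus four with connected boundary and trivial holonomy, such that the closure of every leaf contains one of them.

**Lemma 6.2** (Modifying a handle). *Let $a,b$ be increasing homeomorphisms near $0\in\mathbb R$ that are the identity for $x\le0$. Let $\delta,x_0>0$ be small, with $a(x_0)\le b(x_0)\le x_0$. Then there are $a',b'$, equal to $a,b$ outside $(-\delta,x_0)$, such that*
$$b'a'b'^{-1}a'^{-1}=bab^{-1}a^{-1}\qquad\text{and}\qquad a'(x)<x\ \text{ on }(-\delta,x_0).$$

*Proof.* Put $c=bab^{-1}a^{-1}$ and $\mu=\min(\mathrm{id},c^{-1})$. We need $b'a'=ca'b'$.

If $a(x_0)=x_0$, then $b(x_0)=x_0$. Choose $a'<\mu$ on $(-\delta,x_0)$. Both $a'$ and $ca'$ move every point of this interval down, so they are conjugate there by some $b'$.

Otherwise put $y=b(x_0)$. Then $a<\mathrm{id}$ on $[a(x_0),x_0]$, which contains $y$, and $ca(y)=ba(x_0)<y$. So $a(y)<\mu(y)$, and we may choose $a'=a$ for $x\ge y$ and $a'<\mu$ on $(-\delta,y]$.

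Put $b'=b$ for $x\ge a(x_0)$. This carries the fundamental domain $[a(x_0),x_0]$ of $a'$ to the fundamental domain $[ca'(y),y]$ of $ca'$. Extend $b'$ equivariantly down to $-\delta$. The relation holds for $x\le x_0$ by construction, and for $x\ge x_0$ because $ba=cab$. ∎

**Proposition 6.3.** *A $C^{\infty,0}$ foliation satisfying $(*)$ is a $C^0$ limit of $C^{\infty,0}$ foliations that have spanning families.*

*Proof.* *Step 1: finitely many minimal sets.* There are only finitely many exceptional minimal sets [Bo, §2]. As in [ET, Bo], the compact leaves lie in finitely many foliated $I$-bundles. Subdivide these into pieces that are very thin or have no compact leaf in their interior. Refill each thin piece by a suspension with no interior compact leaf.

This is a $C^0$ small change. It leaves finitely many minimal sets, and $(*)$ still holds.

*Step 2: blowup.* In each minimal set $X$, choose a leaf $L$ as in $(*)$. We choose a compact connected $L_0\subset L$ and a homomorphism $\pi_1(L)\to\mathbb Z^2$ that is surjective on $\pi_1(L_0)$.

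* (a) If $L$ has genus at least two, choose disjoint one-holed tori $T$ and $L_0$. Use intersection numbers with two standard curves in $L_0$.
* (b) Otherwise, choose a pair of pants $L_0$ with three noncompact complementary components. Use intersection numbers with two proper lines crossing it.

The resulting cover of $L$ has infinite genus. In (a) it contains infinitely many copies of $T$. In (b) the cover of $L_0$ is a thickened hexagonal lattice, in which adjacent hexagons have intersection number $\pm1$.

Let $\mathbb Z^2$ act on $(0,1)\cong\mathbb R$ by translations by $1$ and $\sqrt2$. By (KR4), blow up $L$ to the corresponding suspension $L\times[0,1]$, which we call a *packet*. Its interior leaves have infinite genus and trivial holonomy, and the leaves of $L_0\times(0,1)$ are dense in that set.

In one interior leaf, fix a genus four surface $\Sigma$ with connected boundary, and a path from $\Sigma$ to $L_0\times(0,1)$. The modifications below will miss this path, $\Sigma$, and $L_0\times[0,1]$. It therefore suffices to make every leaf meet one of the sets $L_0\times(0,1)$.

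*Step 3: opening the packet.* We describe a modification near $L\times\{1\}$, and make the symmetric one near $L\times\{0\}$. Use a transverse coordinate in which the packet lies locally in $x\le0$. Let $K=(-\delta,x_0)$ be a very short interval.

In case (a), let $a,b$ be the holonomies of standard generators of $T$. They are the identity for $x\le0$. Inverting or interchanging the generators gives another standard pair, provided the base point is joined to $\partial T$ through a suitable corner. So we may assume $a(x_0)\le b(x_0)\le x_0$.

Use Lemma 2.1 to replace $a,b$ by the maps $a',b'$ of Lemma 6.2. The commutator is unchanged, so nothing changes near $\partial T$ or outside $T$. The change is $C^0$ small when $K$ is short. Every altered leaf meets $K$. Every leaf that meets $K$ is carried by $a'$ into the open packet, and from there to $L_0\times(0,1)$.

In case (b), let $\gamma\subset X$ be an attracting curve. Choose a compact connected $L_1\subset L$ containing $L_0$, and containing a neighborhood of $\gamma$ if $\gamma\subset L$. Some component of $L\setminus L_1$ contains a simple closed curve $c$ dividing it into two parts, each containing an end of $L$.

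Each part accumulates on all of $X$, so it contains points arbitrarily near $\gamma$. Lifting the iterates of $\gamma$ from such a point gives an embedded ray that spirals toward $\gamma$ and misses $L_1\cup c$. Join the two rays to form a properly embedded line $\ell\subset L\setminus L_1$ that crosses $c$ once. It has a collar $N(\ell)$ of uniform width. Since $\ell$ does not separate $L$, we can fix an arc from $c$ to $L_0$ missing this collar.

Place $K$ at $c\cap\ell$ in $L\times\{1\}$, and transport it over $N(\ell)$. Along each spiral, its images are the iterates of a wandering interval under the holonomy of $\gamma$. For short $K$, the resulting strip is therefore embedded and uniformly thin, and its thickness tends to zero at both ends. It meets a thin vertical annulus over $c$ only at the crossing. It misses the part of the packet over the chosen arc, and the sets fixed in Step 2.

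Orient $c$ so that its holonomy $h$ satisfies $h(x_0)\le x_0$. Choose a homeomorphism $s$ of $K$ with $s<\min(\mathrm{id},h^{-1})$ on $[0,x_0)$, and shear along $\ell$ by $s$. The change in tangent planes is uniformly small and tends to zero at the ends of the strip. So the result is $C^{\infty,0}$.

A leaf that meets the strip can follow it to $c$, where the new holonomy $sh$ carries it into the open packet. It then follows the chosen arc to $L_0\times(0,1)$.

*Step 4: conclusion.* For short intervals $K$, all these modifications have disjoint supports. A leaf that meets one of the intervals $K$ reaches a set $L_0\times(0,1)$. Any other leaf is a leaf of the blown-up foliation that accumulates on no boundary leaf of a packet. Since every minimal set was blown up, such a leaf lies inside a packet, and it too meets $L_0\times(0,1)$. Thus the surfaces $\Sigma$ form a spanning family. ∎

## 7. Smoothing and filling holes

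**Proposition 7.1.** *A $C^{\infty,0}$ foliation $\mathcal F$ with a spanning family is a $C^0$ limit of smooth foliations in which every leaf meets an affine transversal.*

*Proof.* Enlarge each $\Sigma$ of the family by a collar to a surface $\Sigma^+$.

*Step 1: smoothing outside holes.* Choose a union $\Delta$ of disjoint compact surfaces in leaves, consisting of neighborhoods of the $\Sigma^+$ and finitely many disks. We require that every flow line meet $\mathrm{int}\,\Delta$ in bounded forward and backward time. By (KR2), we may assume that $\mathcal F$ is smooth near $\Delta$.

Put $\partial\Delta$ in general position with respect to the flow. Through each of its points, draw the flow segment that ends, in both directions, at the first point of $\mathrm{int}\,\Delta$. These segments sweep out finitely many vertical walls. Together with $\Delta$ and finitely many further vertical rectangles, they cut $M$ into flow boxes. Prolong each vertical edge until it meets $\mathrm{int}\,\Delta$, and enclose these segments in thin flow boxes, called *tubes*.

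On a slight lateral enlargement of each box, write the leaves as graphs $f_t$. Mollify in $t$, leaving the graphs unchanged near the top and bottom, where they are already smooth. This gives smooth foliations converging to $\mathcal F$, and those on vertically adjacent boxes fit together. Across each wall, away from the tubes, match the graphs on the two sides along one vertical fiber and apply Lemma 2.1.

We obtain smooth foliations $\mathcal G_n$, defined outside thinner cores of the tubes, whose plaques and tangent planes converge to those of $\mathcal F$. They equal $\mathcal F$ on a fixed neighborhood of the $\Sigma^+$ and near the top and bottom of each tube. Shorten the tubes slightly, so that they are disjoint from one another and from the $\Sigma^+$.

Choose thin product neighborhoods $\Sigma^+\times J$ missing the tubes. Call the sets $\Sigma\times J$ *reservoirs*. The interval $J$ is fixed from now on, and $n$ will be large compared with all choices.

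*Step 2: moving the monodromy.* Fix a vertical fiber $\tau$ on the side of a tube. The monodromy $h_n$ of $\mathcal G_n$ around the tube is a diffeomorphism of $\tau$. It is supported in a fixed compact subinterval of the interior and tends uniformly to the identity.

The tubes and the sets $\Sigma^+\times J$ meet each leaf of $\mathcal F$ in a locally finite disjoint family of compact surfaces with connected boundary. The complement of this family in the leaf is connected. Every leaf meets the interior of a reservoir. So each point of $\tau$ can be joined to some $\partial\Sigma\times\mathrm{int}\,J$ by an embedded leafwise arc that avoids the tubes and the sets $\Sigma^+\times J$, except at its initial point and on a final segment across the collar.

Each arc thickens to an embedded vertical rectangle with the same properties. Choose finitely many rectangles whose initial edges $I_1,\dots,I_l$ cover the supports of the $h_n$, and prolong them to the core of the tube. Factor
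$$h_n^{-1}=s_1\cdots s_l,$$
where $s_a$ is smooth, is supported in the interior of $I_a$, and tends uniformly to the identity as $n\to\infty$.

Shear successively along the rectangles by the $s_a$, always using the current foliation. Each shear changes the monodromy only around this tube and one reservoir. There are finitely many shears, with fixed collars, so convergence to $\mathcal F$ is preserved.

After treating every tube, the monodromy around each is trivial. Fill the tubes by Lemma 2.1, using the mollified graphs inside them. We now have smooth foliations, still called $\mathcal G_n$, outside the reservoirs. The monodromy $h$ around each reservoir is compactly supported in $\mathrm{int}\,J$.

For large $n$, every leaf reaches some $\partial\Sigma\times\mathrm{int}\,J$. Otherwise a limit of leaves that fail to do so would contain a leaf of $\mathcal F$ missing the open reservoirs.

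*Step 3: filling the reservoirs.* Every compactly supported smooth diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms [BIP, Ts]. Write $h=[a_3,b_3][a_4,b_4]$.

Choose a smooth coordinate on a subinterval of $J$ that contains $[-30,30]$ in its range. Choose diffeomorphisms $a_1,a_2$ of $J$, infinitely tangent to the identity at $\partial J$, such that
$$a_1(x)=x/2,\qquad a_2(x)=x+1\qquad\text{on }[-20,20].$$
Require also that $0$ attract all of $\mathrm{int}\,J$ under $a_1$. Put $b_1=b_2=\mathrm{id}$.

Since $\prod_{i=1}^4[a_i,b_i]=h$, Lemma 2.1 extends $\mathcal G_n$ smoothly over $\Sigma\times J$ with this holonomy. Use the graphs of $\mathcal F$ over $\Sigma$ and those of $\mathcal G_n$ over the collar. The partition of unity on $\Sigma^+$ is independent of $J$, and matched graphs lie in the same thin product. The result is therefore arbitrarily $C^0$ close to $\mathcal F$, if $J$ is thin and then $n$ is large.

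The interval $(-20,20)$ is an affine transversal. By the choice of $a_1$, it meets every leaf that enters the open reservoir. ∎

Combining (KR1), Propositions 6.3 and 7.1, Lemma 2.4 and Theorem 4.1 gives the following.

**Theorem 7.2.** *A $C^{1,0}$ foliation satisfying $(*)$ is a $C^0$ limit of analytic foliations.* ∎

## 8. Any smooth foliation without torus leaves is a limit of analytic foliations

*Proof of Theorem 1.1.* If $\mathcal F$ has a sphere leaf, it is a fibration by Reeb stability, and Lemma 2.2 applies. Assume that it has none.

Linear holonomy factors through the first homology of a leaf, which is generated by simple closed curves. So a leaf with nontrivial linear holonomy contains an attracting curve.

Suppose $\mathcal F$ is not minimal. Each minimal set is then a compact leaf of genus at least two, or is exceptional. An exceptional minimal set of a $C^2$ foliation contains a leaf with nontrivial linear holonomy, by Sacksteder's theorem [Sa]. It also contains a semiproper leaf, and such a leaf has a Cantor set of ends, by Duminy's theorem [CC]. Thus $(*)$ holds, and Theorem 7.2 applies.

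Suppose $\mathcal F$ is minimal. If it has an invariant measure, that measure is nonatomic and has full support, so (KR3) and Lemma 2.2 apply.

If it has no invariant measure, some leaf $L$ has nontrivial linear holonomy [DKN, Theorem E]. When $L$ has finite type, use Theorem 5.1. Otherwise $L$ has infinite genus or infinitely many ends, so $(*)$ holds and Theorem 7.2 applies. ∎

*Proof of Corollary 1.2.* A torus leaf of a taut foliation is incompressible [No], so Theorem 1.1 applies. A closed 2-form that is positive on a taut foliation stays positive on nearby foliations, which are therefore taut [Su]. Nearby plane fields are homotopic. ∎

*Proof of Corollary 1.3.* Give the suspension an analytic structure in which the projection to the surface is analytic. Its compact leaves cover the surface, so none is a torus. The analytic foliations given by Theorem 1.1 are eventually transverse to the fibers. Their holonomy actions on a fiber are analytic. They converge uniformly to the given action, because the limiting plane field is smooth. ∎
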